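\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{kneser}{Kneser's Theorem}
\newtheorem{cclaim}{Claim}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\def\N{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\title{The density of a random sum-free set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1985 Cameron introduced the following random sum-free set: examine the positive integers in order, and accept with probability $1/2$ each one that is not a sum of two integers already accepted. We answer four questions about the density of this set. We show that with positive probability it has density zero, and indeed has at most $n^{1/2+\eps}$ elements up to $n$ for all large $n$; the exponent $1/2$ is best possible. We show also that with positive probability it has no density. Finally, we prove that the spectrum of densities is discrete above $1/6$, where it consists of the numbers $k/(6k-2)$, and that it has a continuous part below $1/6$. The proofs use a method of Alon, Balogh, Morris and Samotij for tracking the growth of a sumset, together with a new construction of very sparse complete sum-free sets.
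\end{abstract}

\maketitle

\section{Introduction}

How large is a set which is built at random, one element at a time, subject only to avoiding some forbidden configuration? When the candidates arrive in a random order, such a process often stays close to a single deterministic trajectory for a long time, and this fact has had many applications in Extremal and Probabilistic Combinatorics, see e.g.~\cite{BB,Boh}. When the candidates are the positive integers in their natural order, the situation is quite different. The first few choices are never forgotten, and it is not easy even to list the ways in which the process can behave.

We shall study this problem for the equation $x+y=z$. A set containing no solution of this equation is called \emph{sum-free}. Let $R$ be a random subset of $\N=\{1,2,\ldots\}$, containing each integer independently with probability $1/2$, and define $S\subset\N$ recursively by
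$$n\in S \qquad \Longleftrightarrow \qquad n\in R \quad\text{and}\quad n\notin S+S,$$
where $A+B=\{a+b : a\in A,\,b\in B\}$. The set $S$ is the \emph{random sum-free set} of Cameron~\cite{Cam85}. Writing $[n]=\{1,\ldots,n\}$, we shall be concerned with its \emph{density} $d(S)=\lim_{n\to\infty}|S\cap[n]|/n$, if this limit exists.

Cameron~\cite{Cam85,Cam87} discovered that $S$ consists entirely of odd numbers with probability about $0.218$, and that it then almost surely has density $1/4$. More generally, call a sum-free set $P\subset\ZZ_q$ \emph{complete} if $P+P=\ZZ_q\setminus P$. It was proved in~\cite{Cam87} that, for every such $P$, with positive probability all elements of $S$ lie in $P$ modulo~$q$, and that in this case $d(S)=|P|/2q$ almost surely. Calkin~\cite{Cal} extended the first of these statements to sum-free sets of integers whose representation function grows quickly enough. Calkin and Cameron~\cite{CC} showed that the complete modular sets do not account for everything: with positive probability $2$ is the only even element of $S$, in which case the density is $1/6$. More recently Haviv and Levy~\cite{HL}, answering a question of Cameron, proved that the numbers $|P|/2q$ are dense in $[0,1/6]$.

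In every case in which the density of $S$ has been determined, it is a positive rational number. Indeed, Cameron~\cite{Cam87} conjectured a decomposition of the probability space, up to a null set, into countably many pieces, on each of which the density is a fixed rational. The following questions arise from his work (see~\cite{Cam87,Portrait,Talk}, and also~\cite[Section~1.2]{HL}), and to the best of our knowledge all four have remained open. Is the density of $S$ almost surely positive? Does it almost surely exist? Is its distribution discrete above $1/6$? Does this distribution have a continuous part below $1/6$?

By contrast, a \emph{uniformly} chosen sum-free subset of $[n]$ is now well understood. Green~\cite{Green} and Sapozhenko~\cite{Sap} proved the conjecture of Cameron and Erd\H{o}s that there are $O(2^{n/2})$ such sets, and Alon, Balogh, Morris and Samotij~\cite{ABMS} counted those of a given size and described their typical structure. In this paper we shall use an idea from~\cite{ABMS}, and a new construction, to answer all four questions. Our main result gives a negative answer to the first, in a strong form.

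\begin{thm}\label{thm:zero}
For every $\eps>0$, with positive probability
$$|S\cap[n]|\,\le\, n^{1/2+\eps}$$
for all sufficiently large $n$. In particular, $d(S)=0$ with positive probability.
\end{thm}

The exponent $1/2$ cannot be reduced, since almost surely $|S\cap[n]|\ge(\sqrt2-o(1))\sqrt n$ (see Section~\ref{sec:prelim}). The answer to the second question is also negative.

\begin{thm}\label{thm:none}
With positive probability, $S$ does not have a density.
\end{thm}

Above density $1/6$, on the other hand, Cameron's modular examples are the only ones. This holds without assuming that the density exists.

\begin{thm}\label{thm:above}
The following holds almost surely. If $\limsup_{n\to\infty}|S\cap[n]|/n>1/6$, then there exist $k\in\N$ and a complete sum-free set $P=-P\subset\ZZ_{3k-1}$ of size $k$ such that
$$S\,=\,\big\{n\in R \,:\, n\bmod (3k-1)\in P\big\},$$
and hence $d(S)=k/(6k-2)$.
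\end{thm}

Each of the values $1/4,\,1/5,\,3/16,\ldots$ occurs with positive probability, by Cameron's theorem applied to $P=\{k,\ldots,2k-1\}$. The example of Calkin and Cameron shows that the inequality in the hypothesis must be strict. Our next theorem answers the last of the four questions.

\begin{thm}\label{thm:below}
There is an event of positive probability, conditioned on which $S$ almost surely has a density in $(0,1/6)$, and the distribution of $d(S)$ has no atoms.
\end{thm}

Thus $d(S)$ is irrational with positive probability. Each of Theorems~\ref{thm:none} and~\ref{thm:below} rules out a countable decomposition of the kind proposed in~\cite{Cam87}, however the pieces are chosen.

Our starting point is the method used in~\cite[Section~5]{ABMS} to count sets with small sumset. If the elements of a set are revealed one at a time, then only a few of them can contribute many new sums. Each of the others gives a translate which lies almost inside the existing sumset, and this confines it to a small set. We shall apply this argument to the translates of $S$ by its own elements (see Lemma~\ref{lem:new}), and deduce that $S$ almost avoids the popular differences of the twice larger set $\N\setminus(S+S)$. Theorem~\ref{thm:above} then follows by the two-step scheme of~\cite{ABMS}: a stability theorem for dense sets gives the approximate structure, and a separate argument removes the exceptional elements.

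The same lemma indicates where other behaviour should be sought: the process can settle only in a set whose elements create almost no new sums. Theorem~\ref{thm:zero} is a consequence of the following deterministic statement, which provides very sparse sets of this kind.

\begin{thm}\label{thm:set}
For every $\eps>0$ there exist $c>0$ and a sum-free set $U\subset\N$ such that the following holds for all sufficiently large $n$. We have $|U\cap[n]|\le n^{1/2+\eps}$, and if $n\notin U$ then there are at least $n^c$ pairs $(x,y)\in U^2$ with $x+y=n$.
\end{thm}

The difficulty is that such a set is determined by a finite initial segment, so it cannot be built in stages. We shall instead find a finite family of sparse sets, defined by their digits in a large base, in which the complement of each member is a union of sumsets of members. We then place these sets in suitable residue classes. Digit expansions were used to solve systems of equations in sets of integers by Je\.z~\cite{Jez}, and the idea of storing several unknown sets in the residue classes of one set appears in work of Je\.z and Okhotin~\cite{JO}. The new features here are that every sum must be represented many times, and that the unused residue classes must be covered using only sparse sets.

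The paper is arranged as follows. Section~\ref{sec:prelim} collects our tools, and in Section~\ref{sec:new} we prove Theorem~\ref{thm:above}. The two halves of the construction are given in Sections~\ref{sec:digits} and~\ref{sec:cyclic}, and in Section~\ref{sec:proofs} we combine them to prove the remaining theorems.

\section{Preliminaries}\label{sec:prelim}

In this section we fix some notation, state two classical theorems, and give a criterion for the process to stay inside a prescribed set.

\subsection{The available integers}

Let $\xi_n$ be the indicator of the event $n\in R$, and let
$$T\,=\,\N\setminus(S+S)$$
be the set of \emph{available} integers, so that $S=R\cap T$. The event $n\in T$ is determined by $\xi_1,\ldots,\xi_{n-1}$, and therefore $S$ is an evenly distributed half of $T$.

\begin{lemma}\label{lem:half}
Almost surely, for every compact Abelian group $G$, every $\alpha\in G$ and every continuous function $\psi$ on $G$,
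\begin{equation}\label{eq:half}
\sum_{n\in S\cap[N]}\psi(n\alpha)\,=\,\frac12\sum_{n\in T\cap[N]}\psi(n\alpha)+o(N).
\end{equation}
\end{lemma}

\begin{proof}
For each real $\theta$, the sums $M_N(\theta)=\sum_{n\le N}(\xi_n-\frac12)1_T(n)e^{2\pi in\theta}$ form a martingale with increments of modulus at most $1/2$. By Azuma's inequality, $|M_N(\theta)|>N^{2/3}$ with probability at most $4\exp(-N^{1/3})$. Changing $\theta$ by at most $N^{-2}$ changes $M_N(\theta)$ by $O(1)$. A union bound over $N^2$ values of $\theta$ and the Borel--Cantelli Lemma therefore give $\sup_\theta|M_N(\theta)|=o(N)$ almost surely. This proves~\eqref{eq:half} for all characters at once, and every continuous $\psi$ is a uniform limit of linear combinations of characters.
\end{proof}

In particular, if $s=|S\cap[N]|$, then $N\le|T\cap[N]|+\binom{s+1}{2}=2s+\binom{s+1}{2}+o(N)$. This gives the lower bound stated after Theorem~\ref{thm:zero}.

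\subsection{Compact groups}

We write $m$ for the Haar probability measure of a compact Abelian group. The following proposition is the standard description of correlations in terms of the Kronecker factor, see~\cite{EW,Fur}. The function $f$ is the conditional expectation of $1_E$ on that factor.

\begin{prop}\label{prop:kron}
Let $\tau$ be an invertible ergodic measure-preserving map of a standard probability space $(X,\nu)$, and let $E\subset X$ be measurable. There exist a compact metrizable Abelian group $G$, an element $\alpha$ generating a dense subgroup of $G$, and a measurable function $f\colon G\to[0,1]$ with $\int f\,dm=\nu(E)$, such that the continuous function $\rho(y)=\int f(x)f(x+y)\,dm(x)$ satisfies
$$\sum_{n\le N}\big|\nu(E\cap\tau^{-n}E)-\rho(n\alpha)\big|\,=\,o(N).$$
\end{prop}

Recall also that, for such an $\alpha$, the sequence $(n\alpha)_{n\in\N}$ is equidistributed in $G$. Our stability result will come from the following theorem of Kneser~\cite{Kne}.

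\begin{kneser}
Let $A$ and $B$ be non-empty compact subsets of a compact Abelian group, with $m(A+B)<m(A)+m(B)$. Then the stabilizer $H=\{h : h+A+B=A+B\}$ is an open subgroup, and
$$m(A+B)\,=\,m(A+H)+m(B+H)-m(H).$$
\end{kneser}

In a finite group, it follows that $|A+B|\ge|A|+|B|-1$ whenever $A+B$ has trivial stabilizer.

\subsection{Trapping the process}

The case $U^-=U^+$ of the next lemma is essentially the criterion of Cameron~\cite{Cam87} and Calkin~\cite{Cal}. We shall need to allow a gap between the two sets.

\begin{lemma}\label{lem:trap}
Let $c>0$, and let $U^-\subset U^+\subset\N$ satisfy $(U^++U^+)\cap U^-=\emptyset$. Suppose that for every sufficiently large $n\notin U^+$ there are at least $n^c$ pairs $(x,y)\in U^-\times U^-$ with $x+y=n$. Then, with positive probability,
\begin{equation}\label{eq:trap}
R\cap U^-\,\subset\, S\,\subset\, U^+.
\end{equation}
\end{lemma}

\begin{proof}
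Distinct sets $\{x,y\}$ with $x+y=n$ are disjoint. Hence a large $n\notin U^+$ fails to be a sum of two elements of $R\cap U^-$ with probability at most $(3/4)^{n^c/2}$. If $n_0$ is large enough, it follows that with positive probability there is no such failure with $n>n_0$. The event $R\cap[n_0]\subset U^+$ also has positive probability, and depends only on coins outside $U^-$. So with positive probability both events hold.

In that case we verify~\eqref{eq:trap} by induction. Suppose that it holds below $n$. If $n\in R\cap U^-$, then $n\notin U^++U^+$, so $n\notin S+S$, and hence $n\in S$. If $n\notin U^+$, then either $n\notin R$, or $n$ is a sum of two smaller elements of $R\cap U^-$, which belong to $S$. In both cases $n\notin S$.
\end{proof}

\section{Counting new sums}\label{sec:new}

In this section we prove Theorem~\ref{thm:above}. We begin with the form of the argument from~\cite{ABMS} that we need. We add the translates $S+s$ to the sumset one at a time, in \emph{decreasing} order of $s$, so that the new sums at each step are decided by fresh coins.

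\begin{lemma}\label{lem:new}
Almost surely, for every finite set $F\subset S$,
$$\sum_{s\in F}\big|T\cap(T+s)\cap[N]\big|\,\le\,2N+o(N).$$
\end{lemma}

\begin{proof}
Fix a finite set $F\subset\N$; there are only countably many choices. For $s\in F$, let $O_s$ be the union of the sets $S+s'$ with $s'\in F$ and $s'>s$. The event that $n\in T$ and $n+s\notin O_s$ is determined by $\xi_1,\ldots,\xi_{n-1}$. By the strong law for martingales with bounded increments, almost surely
$$\big|\big((S+s)\setminus O_s\big)\cap[N]\big|\,=\,\frac12\,\big|\big((T+s)\setminus O_s\big)\cap[N]\big|+o(N).$$
The sets $(S+s)\setminus O_s$ are pairwise disjoint, so the left-hand sides sum to at most $N$. If $F\subset S$, then $O_s\subset S+S$, and so $(T+s)\setminus O_s\supset T\cap(T+s)$. The lemma follows.
\end{proof}

For the rest of the section, fix an outcome for which the conclusions of Lemmas~\ref{lem:half} and~\ref{lem:new} hold, and for which $S$ has upper density greater than $1/6$. By~\eqref{eq:half}, there is a sequence $N_i\to\infty$ with
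$$\frac{|T\cap[N_i]|}{N_i}\,\to\, d\,>\,\frac13.$$
We shall pass to subsequences of $(N_i)$ without changing notation. We first find the approximate structure of $T$.

\begin{prop}\label{prop:stab}
There exist $q\in\N$ and a set $P=-P\subset\ZZ_q$ with $|P|\le(q+1)/3$ such that $\{n\in T : n\bmod q\notin P\}$ has density zero.
\end{prop}

\begin{proof}
Let $\tau$ be the shift on $\{0,1\}^\ZZ$, let $E=\{x : x_0=1\}$, and let $\mu$ be a weak limit of the uniform measures on the orbit segments $(\tau^n1_T)_{n\in[N_i]}$. Then $\mu$ is $\tau$-invariant, $\mu(E)=d$, and
$$\sum_{s\in S}\mu(E\cap\tau^{-s}E)\,\le\,2,$$
by Lemma~\ref{lem:new}. The corresponding sum is therefore finite for almost every ergodic component of $\mu$. Choose such a component $\nu$ with $\nu(E)\ge d$, and let $G$, $\alpha$, $f$ and $\rho$ be given by Proposition~\ref{prop:kron}. Then $\sum_{s\in S\cap[N]}\rho(s\alpha)=o(N)$, and so, by~\eqref{eq:half},
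\begin{equation}\label{eq:avoid}
\sum_{n\in T\cap[N]}\rho(n\alpha)\,=\,o(N).
\end{equation}

\begin{claim*}
There is a compact set $A\subset G$ with $m(A)>1/3$ such that $\rho>0$ on $A-A$.
\end{claim*}

\begin{proof}[Proof of claim]
The set $A_0=\{f>0\}$ has measure at least $d$. Let $(B_j)$ be a decreasing base of open neighbourhoods of $0$. The functions $x\mapsto m\big((A_0-x)\cap B_j\big)/m(B_j)$ converge to $1_{A_0}$ in $L^1$, and hence almost everywhere along a subsequence. Let $A$ be a compact set, of measure greater than $1/3$, on which this subsequence tends to $1$. If $x,x'\in A$, then $A_0-x$ and $A_0-x'$ each occupy more than half of some $B_j$. Their intersection thus has positive measure, and so $\rho(x-x')>0$.
\end{proof}

Let $\delta>0$ be the minimum of $\rho$ on $A-A$, and set $\psi=\min\{1,\rho/\delta\}$. By~\eqref{eq:avoid} and equidistribution,
$$|T\cap[N]|\,\le\,\sum_{n\le N}\big(1-\psi(n\alpha)\big)+o(N)\,\le\,\big(1-m(A-A)+o(1)\big)N.$$
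Hence $m(A-A)\le1-d<2m(A)$, and we may apply Kneser's Theorem. The stabilizer $H$ of $A-A$ is open, so we may identify $G/H$ with some $\ZZ_q$ in such a way that $\alpha+H$ corresponds to $1$. If $A$ meets $k$ cosets of $H$, then $k\ge(q+1)/3$, and $A-A$ is the union of exactly $2k-1$ cosets. Let $P$ be the set of remaining cosets. Then $P=-P$ and $|P|=q-2k+1\le(q+1)/3$. Since $\rho(n\alpha)\ge\delta$ whenever $n\bmod q\notin P$, the proposition follows from~\eqref{eq:avoid}.
\end{proof}

It remains to show that a single exceptional element of $S$ would be too costly.

\begin{proof}[Proof of Theorem~\ref{thm:above}]
Let $q$ and $P$ be given by Proposition~\ref{prop:stab}. We may assume that, for each $a\in\ZZ_q$, the elements of $T$ congruent to $a$ have a density $t_a\le1/q$ along $(N_i)$. By~\eqref{eq:half}, the corresponding density for $S$ is $t_a/2$. Now
$$\sum_{a\in P}\Big(\frac1q-t_a\Big)\,=\,\frac{|P|}{q}-d\,<\,\frac1{3q},$$
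so $t_a>2/(3q)$ for every $a\in P$. On the other hand, if $s\in S$ then $S+s$ is disjoint from $T$, and so $t_{a+s}+t_a/2\le1/q$ for every $a$. Thus $a$ and $a+s$ cannot both lie in $P$; in other words, $S$ avoids $P-P$ modulo $q$. Since $S$ meets every class in $P$, we also have $P\cap(P-P)=\emptyset$.

Let $\ZZ_{q'}$ be the quotient of $\ZZ_q$ by the stabilizer of $P-P$, let $P'$ be the image of $P$, and put $k=|P'|$. Then $P'=-P'$, and both $P'$ and the image of $S$ avoid $P'-P'=P'+P'$. Moreover, $k/q'\ge|P|/q\ge d>1/3$, and $|P'+P'|\ge2k-1$ by Kneser's Theorem. Therefore
$$3k-1\,\le\,|P'|+|P'+P'|\,\le\, q'\,<\,3k.$$
It follows that $q'=3k-1$, that $P'$ is complete and sum-free, and that every element of $S$ lies in $P'$ modulo $q'$. Every integer which lies in $P'$ modulo $q'$ is then available, so $S$ has the stated form. Its density is $k/(6k-2)$, by~\eqref{eq:half}.
\end{proof}

\section{Digits and sumsets}\label{sec:digits}

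In this section we construct the finite family of sparse sets described in the Introduction. From now on $b$ is a sufficiently large prime, and $L=\lfloor\sqrt b\,(\log b)^2\rfloor$. Intervals are intervals of integers. We write $x_0,x_1,\ldots$ for the digits of $x\in\N$ in base $b$, starting with the least significant and continuing with zeros for ever.

\begin{defn}
Let $0\in V\subset[0,b-2]$ with $|V|\le L$, let $V_0\subset V$, and for each $a\in V$ let $\varphi(a)\subset V$. Suppose that
\begin{enumerate}
\item[(D1)] $\varphi(a)=\varphi(a+1)$ whenever $a,a+1\in V$;
\item[(D2)] $0\in\varphi(a)$ whenever $a\in V$ and $a<b/20$.
\end{enumerate}
The \emph{digit set} defined by $(V,V_0,\varphi)$ is
$$\big\{x\in\N \,:\, x_0\in V_0 \text{ and } x_{i+1}\in\varphi(x_i)\text{ for every } i\ge0\big\}.$$
Let $\D$ denote the (finite) family of all digit sets.
\end{defn}

For example, if $0\in F\subset[0,b-2]$ and $|F|\le L$, then the set $K(F)$ of positive integers with all digits in $F$ is a digit set. Note that
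\begin{equation}\label{eq:sparse}
|Y\cap[n]|\,\le\, L\cdot n^{\log_bL}\qquad\text{for every } Y\in\D,
\end{equation}
and that $\log_bL\to1/2$ as $b\to\infty$.

Given $A,B,Z\subset\N$, we say that the pair $(A,B)$ \emph{covers} $Z$ if there exists $c>0$ with the following property. For every $q$ coprime to $b$, and every sufficiently large $z\in Z$ (depending on $q$), each residue class modulo $q$ contains at least $z^c$ elements of $A\cap(z-B)$. We shall verify this by finding cubes: a \emph{cube of dimension $k$} is a set of the form $\{x+\sum_{i\in J'}b^i : J'\subset J\}$, where $J$ is a set of $k$ non-negative integers.

\begin{lemma}\label{lem:cube}
If $A\cap(z-B)$ contains a cube of dimension $\lfloor\log_bz\rfloor-2$ for every sufficiently large $z\in Z$, then $(A,B)$ covers $Z$.
\end{lemma}

\begin{proof}
If $u$ is a unit modulo $q$ and $\emptyset\ne X\subsetneq\ZZ_q$, then $|X+\{0,u\}|>|X|$. Hence the subset sums of any $q-1$ powers of $b$ represent every class modulo $q$. A cube of dimension $k\ge q$ therefore has at least $2^{k-q}$ elements in each class.
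\end{proof}

To find many representations of an integer $z$, we first rewrite it so that its digits are all large. Let $\ell=\lfloor\log_bz\rfloor$, and define
\begin{equation}\label{eq:s}
s_i\,=\,z_i-c_i+b\,c_{i+1}\qquad(i\ge0),
\end{equation}
where $c_0=0$, where $c_{i+1}\in\{0,1\}$ is chosen so that $b/2\le s_i<3b/2$ if $i<\ell$, and where $c_{i+1}=0$ if $i\ge\ell$. Then $z=\sum_is_ib^i$, and we have $0\le s_\ell\le b-1$ and $s_i=0$ for $i>\ell$.

\begin{lemma}\label{lem:full}
There exist sets $F_0,F_1\subset[0,b-2]$ of size $O(\sqrt b)$, each containing $0$, such that the following hold.
\begin{enumerate}[$(a)$]
\item $\big(K(F_0),K(F_0)\big)$ covers $\N$.
\item $\big(K(F_1),K(F_1)\big)$ covers the set of integers with leading digit $b-1$, and no element of $K(F_1)+K(F_1)$ has leading digit $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every interval in $[0,b]$ has a subset of size $O(\sqrt b)$ with the same sumset: take its multiples of $\lceil\sqrt b\rceil$, together with its elements within distance $\lceil\sqrt b\rceil$ of either end. Let $F_0'$ and $F_1'$ be such subsets of $[0,b-3]$ and $[b/10,4b/5]$ respectively, and set $F_r=\{0\}\cup(F_r'+\{0,1\})$ for $r\in\{0,1\}$.

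Given $z$ and $i<\ell$, write $s_i-1=a+a'$ with $a,a'\in F_r'$. We may then take $(x_i,y_i)$ to be either $(a,a'+1)$ or $(a+1,a')$. We can also write $s_\ell=x_\ell+y_\ell$ with $x_\ell,y_\ell\in F_r$, provided that $r=0$ or $z_\ell=b-1$. Fixing the choices at $i=0$ and $i=1$ so that $x_0>0$ and $y_1>0$, we obtain a cube of dimension $\ell-2$, and Lemma~\ref{lem:cube} applies.

Finally, if $x,y\in K(F_1)$ and the larger of the two has $k$ digits, then $b^k/10\le x+y<2b^k$, so the leading digit of $x+y$ is not $2$.
\end{proof}

We now come to the main result of the section.

\begin{prop}\label{prop:digits}
Let $Y\in\D$, and let $z\notin Y$ with $z\ge b^3$. There exist $A,B\in\D$ such that $(A+B)\cap Y=\emptyset$, and such that $A\cap(z-B)$ contains a cube of dimension $\lfloor\log_bz\rfloor-2$.
\end{prop}

Let us first describe the idea. The integer $z$ typically fails to lie in $Y$ because it contains a forbidden pair of consecutive digits. We shall force every element of $A$ to contain a certain pair of digits $f,t$ somewhere in its expansion. The digits of $B$ will be chosen so that, when an element of $B$ is added, this pair becomes either the forbidden pair (up to a harmless carry), or a pair containing a digit which $Y$ never uses. Since $Y$ uses only $o(b)$ digits, there is plenty of room to do this.

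\begin{proof}[Proof of Proposition~\ref{prop:digits}]
Let $Y$ be defined by $(V,V_0,\varphi)$, and let $\ell$, $c_i$ and $s_i$ be as in~\eqref{eq:s}. Let $j$ be the first position at which $z$ violates the definition of $Y$. Thus either $j=0$ and $z_0\notin V_0$, or
$$j\ge1,\qquad z_{j-1}\in V\qquad\text{and}\qquad z_j\notin\varphi(z_{j-1}).$$
We assume that $j\ge1$, and deal with the simpler case $j=0$ at the end. By (D2) we have $j\le\ell+1$, and if $j=\ell+1$ then $z_\ell\ge b/20$. So $s_{j-1}\ge b/25$ in all cases, and $s_{j-1}\ge b/2$ if $j\le\ell$.

Let $V^*$ be the set of integers $n$ such that $n$ or $n+1$ is congruent modulo $b$ to an element of $V$. It is a union of at most $2L$ residue classes. A \emph{split} of an integer $s$ is an ordered pair of elements of $[0,b-2]$ with sum $s$. Every $s\in[b/25,3b/2]$ has at least $b/25$ splits, and if $s\ge b/2$ then it has at least $b/25$ splits whose first entry is at least $b/20$.

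\bigskip
\noindent\textbf{Step 1:} The special digits.
\medskip

We choose three splits in turn. Each condition below excludes only $O(L)=o(b)$ of them, so the choices are possible.
\begin{itemize}
\item Choose a split $(t,e_1)$ of $s_j$. Take $e_1=0$ if $s_j<b/25$, and otherwise require that $t\notin V^*$.
\item If $j<\ell$, choose a split $(u,e_2)$ of $s_\ell$. Take $e_2=0$ if $s_\ell<b/25$, and otherwise require that $t+e_2\notin V^*$. If $j\ge\ell$, set $u=e_2=0$.
\item Choose a split $(f,e_0)$ of $s_{j-1}$ such that none of $f$, $f+e_1$, $f+e_2$ and $t+e_0$ lies in $V^*$, and $f$ is at distance at least $2$ from each of $0$, $t$ and $u$. If $j\le\ell$, require also that $f\ge b/20$.
\end{itemize}

\medskip
\noindent\textbf{Step 2:} The set $B$.
\medskip

Form a set $X$ by taking $\lceil\sqrt b\rceil$ integers from each class modulo $6$ in each of the intervals $[b/4,b/3]$ and $[2b/3,3b/4]$, in such a way that $X+\{0,1\}+\{f,t\}$ is disjoint from $V^*$. Again only $O(L)$ integers are excluded. Set
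$$E\,=\,\{0,e_0,e_1,e_2\}\cup\big(X+\{0,1\}\big)\qquad\text{and}\qquad B=K(E)\in\D.$$
Our choices ensure that, for every $a\in E$,
\begin{equation}\label{eq:force}
f+a\in V^*\ \Longrightarrow\ a=e_0,\qquad\text{and}\qquad t+a\in V^*\ \Longrightarrow\ a=e_1.
\end{equation}

\medskip
\noindent\textbf{Step 3:} The set $A$.
\medskip

For each integer $s$ with $b/2\le s<3b/2$, and each $r\in\{0,3\}$, let $X_{s,r}$ be the set of $h\in(s-1-X)\cap[b/10,9b/10]$ such that $h\equiv r\pmod6$, and $h$ is at distance at least $3$ from each of $f$, $t$ and $u$. Then $|X_{s,r}|\ge\sqrt b/2$, as one sees by using the first interval of Step~2 if $s<b$, and the second otherwise. A uniform random sample of $\lceil4\sqrt b\log b\rceil$ digits misses a given $X_{s,r}$ with probability at most $b^{-2}$, so some such sample meets all $2b$ of them. Hence there are sets $D'\subset\bigcup_sX_{s,0}$ and $F'\subset\bigcup_sX_{s,3}$, of size $O(\sqrt b\log b)$, such that
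\begin{equation}\label{eq:hit}
s-1\in(D'+X)\cap(F'+X)\qquad\text{whenever } b/2\le s<3b/2.
\end{equation}
Put $D=D'+\{0,1\}$ and $F=\{0,t,u\}\cup(F'+\{0,1\})$. Any two of the sets $D$, $\{f\}$ and $F$ are at distance at least $2$ from each other.

Let $A$ be the set of integers whose sequence of digits consists of some (possibly no) elements of $D$, followed by $f$, then by $t$, and then by elements of $F$. This is the set defined by $\big(D\cup\{f\}\cup F,\,D\cup\{f\},\,\varphi_A\big)$, where $\varphi_A=D\cup\{f\}$ on $D$, $\varphi_A(f)=\{t\}$, and $\varphi_A=F$ on $F$. Condition (D1) holds by the separation just noted. Condition (D2) holds because $\min D\ge b/10$, and because $f\ge b/20$ unless $j=\ell+1$, in which case $t=0$. Thus $A\in\D$.

\bigskip
\noindent\textbf{Step 4:} The cube.
\medskip

Set $(x_{j-1},y_{j-1})=(f,e_0)$ and $(x_j,y_j)=(t,e_1)$, and if $j<\ell$ set $(x_\ell,y_\ell)=(u,e_2)$. For each remaining $i<\ell$, use~\eqref{eq:hit} to write $s_i-1=h+a$ with $a\in X$, where $h\in D'$ if $i<j-1$, and $h\in F'$ if $i>j$. Let $(x_i,y_i)$ be either $(h,a+1)$ or $(h+1,a)$. All other digits are zero. Every such choice gives $x\in A$ and $y\in B$ with $x+y=\sum_is_ib^i=z$. There are at least $\ell-2\ge1$ free positions, so we have found the required cube.

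\bigskip
\noindent\textbf{Step 5:} $A+B$ is disjoint from $Y$.
\medskip

Suppose that $x\in A$, $y\in B$ and $w=x+y\in Y$. There is an $i\ge1$ with $x_{i-1}=f$ and $x_i=t$. Let $\gamma\in\{0,1\}$ be the carry into position $i-1$ when $x$ and $y$ are added. Since $w_{i-1}\in V$, we have $f+y_{i-1}\in V^*$, and so $y_{i-1}=e_0$ by~\eqref{eq:force}. Hence, by~\eqref{eq:s},
$$x_{i-1}+y_{i-1}+\gamma\,=\,s_{j-1}+\gamma\,=\,\zeta+b\,c_j,\qquad\text{where}\quad\zeta=z_{j-1}-c_{j-1}+\gamma.$$
Now $-1\le\zeta\le b-1$, and $\zeta$ is congruent modulo $b$ to $w_{i-1}\in[0,b-2]$. It follows that $w_{i-1}=\zeta$, and that the carry into position $i$ is $c_j$. Moreover $|w_{i-1}-z_{j-1}|\le1$, so $\varphi(w_{i-1})=\varphi(z_{j-1})$ by (D1).

Since $w_i\in V$, a second application of~\eqref{eq:force} gives $y_i=e_1$. Therefore $w_i\equiv s_j+c_j\equiv z_j\pmod b$, and so $w_i=z_j\notin\varphi(w_{i-1})$. This contradicts our assumption that $w\in Y$.

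\medskip
Finally, if $j=0$, then we omit $f$, $e_0$ and $D$ throughout, and let $A$ consist of the positive integers $x$ with $x_0=t$ and all digits in $F$. The cube is obtained as in Step~4. If $x\in A$, $y\in B$ and $w=x+y\in Y$, then $y_0=e_1$ by~\eqref{eq:force}, and so $w_0=z_0\notin V_0$, which is again a contradiction.
\end{proof}

\section{A construction in cyclic groups}\label{sec:cyclic}

Proposition~\ref{prop:digits} tells us which sumsets should be used to cut out each digit set. We now arrange for exactly these sums to occur, by assigning residue classes to the sets. Let $I$ be a finite set of \emph{types}, with a distinguished element $o$, and let $\G\subset I^3$ be an arbitrary set of triples, which we call \emph{gates}.

\begin{prop}\label{prop:cyclic}
There exist $q\in\N$, each of whose prime factors is $2$, $5$ or greater than $b$, and disjoint non-empty sets $C_i\subset\ZZ_q$, for $i\in I$, with the following properties.
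\begin{enumerate}
\item[\textup{(C1)}] If $(C_i+C_j)\cap C_k\ne\emptyset$, then $(i,j,k)\in\G$ or $(j,i,k)\in\G$.
\item[\textup{(C2)}] If $(i,j,k)\in\G$, then $C_k\subset C_i+C_j$.
\item[\textup{(C3)}] $C_o+C_o$ contains every element outside $\bigcup_{i\in I}C_i$.
\item[\textup{(C4)}] If $(i,j,k)\in\G$, then $(a+C_j)\cap C_k\ne\emptyset$ for some unit $a\in C_i$.
\end{enumerate}
\end{prop}

The main point is to obtain (C3) together with (C1) and (C2); the last property is needed only for Theorem~\ref{thm:below}. We shall use the following small configuration.

\begin{lemma}\label{lem:gadget}
Let $p_1,p_2>10^9$ be distinct primes, let $G=\ZZ_2\times\ZZ_{p_1}\times\ZZ_{p_2}$, and set
\begin{gather*}
\Gamma=\big\{(a,10^r,10^r) : a\in\ZZ_2,\ r\in[8]\big\},\qquad \Lambda=\Gamma\cup\big\{(v_0,v_1,v_2) : v_1=0\text{ or }v_2=0\big\},\\
\Omega=\big\{(v_0,v_1,v_2) : v_0=1\big\}\setminus(\Lambda+\Gamma).
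\end{gather*}
Then $\Omega$ is sum-free and disjoint from $\Lambda+\Gamma$, and $\Lambda+\Lambda=\Omega+\Gamma=G$.
\end{lemma}

\begin{proof}
Only the equality $\Omega+\Gamma=G$ needs proof. Given $v\in G$, let $\gamma_r=(v_0+1,10^r,10^r)$ for $r\in[8]$. If $v-\gamma_r\in\Lambda+\Gamma$, then for some $r',r''\in[8]$ we have
$$v_1=10^r+10^{r'},\qquad v_2=10^r+10^{r'}\qquad\text{or}\qquad v_1=10^r+10^{r'}+10^{r''}.$$
By uniqueness of decimal expansions, these alternatives account for at most two, two and three values of $r$, respectively. Hence $v-\gamma_r\in\Omega$ for some $r\in[8]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyclic}]
Let $b<p_1<p_2<p_3<p_4$ be primes, each sufficiently large in terms of $|I|$ and its predecessors. Let $G$, $\Gamma$, $\Lambda$ and $\Omega$ be as in Lemma~\ref{lem:gadget}, and set $H=G\times\ZZ_{p_3}$. We shall work in the cyclic group $H\times\ZZ_5\times\ZZ_{p_4}$, of order $q=10p_1p_2p_3p_4$. First we define some subsets of $H$, in which every point carries a type.

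For each $(\sigma,k)\in\Lambda\times I$ we form a \emph{basic block}. It has one \emph{special} point, with $G$-coordinate $\sigma$ and type $k$. It also has, for each $(\gamma,i)\in\Gamma\times I$, exactly $|I|+2$ \emph{ordinary} points with $G$-coordinate $\gamma$ and type $i$. The $\ZZ_{p_3}$-coordinates of all the points of all the basic blocks are taken to be distinct powers of $10$, each smaller than $p_3/3$. Thus a sum of two or three such points determines its summands up to order. In particular, the differences $x-x'$ of distinct points are all different. A \emph{block} is a translate of a basic block by an element of $\{0\}\times\ZZ_{p_3}$, with the types carried along.

Next we define a set $W\subset\Omega\times\ZZ_{p_3}$. Let $\Delta$ be the set of differences of two distinct points of the same basic block. Every element of $(\Omega\times\ZZ_{p_3})\setminus\Delta$ belongs to $W$, and has type~$o$. Now let $x$ be a point of a basic block, with type $k$ and $G$-coordinate $v$, and fix $\gamma\in\Gamma$ with $v-\gamma\in\Omega$. For each gate $(i,j,k)$, choose an ordinary point $x'$ of the same basic block, with $G$-coordinate $\gamma$ and type $i$, using different points for different gates. Put $x-x'$ into $W$, with type $j$. We do this for every $x$, and put no other element of $\Delta$ into $W$. Since the differences are distinct, no element receives two types.

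\begin{cclaim}\label{cl:block}
Every block $B$ has the following properties.
\begin{enumerate}[$(a)$]
\item If $x'\in B$, $w\in W$ and $x'+w\in B$ have types $i$, $j$ and $k$, then $(i,j,k)\in\G$.
\item If $x\in B$ has type $k$ and $(i,j,k)\in\G$, then $x=x'+w$ for some $x'\in B$ of type $i$ and $w\in W$ of type $j$.
\item Every $h\in H\setminus B$ is the sum of a point of $B$ and a point of $W$, both of type $o$.
\end{enumerate}
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:block}]
We may assume that $B$ is basic. Parts $(a)$ and $(b)$ follow from the definition of $W$, since $0\notin W$. For $(c)$, choose $\gamma\in\Gamma$ such that the $G$-coordinate of $h$ lies in $\gamma+\Omega$, and let $x_1,x_2,x_3\in B$ be distinct ordinary points of type $o$ with $G$-coordinate $\gamma$. It suffices to show that $h-x_r\notin\Delta$ for some $r$.

Suppose instead that, for each $r\in[3]$, we have $h-x_r=y_r-y_r'$ with $y_r$ and $y_r'$ in a common basic block. Then $y_r'\ne x_r$, since otherwise $h=y_r\in B$. For $r\in\{2,3\}$ we have
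$$x_1+y_1+y_r'\,=\,x_r+y_r+y_1',$$
so $x_r$ is one of the three points on the left, and it can only be $y_1$. Thus $x_2=x_3$, which is a contradiction.
\end{proof}

Call an ordered pair of blocks $(B,B')$ \emph{compatible} if, whenever $x\in B$, $x'\in B'$ and $x+x'\in W$, the types of these three points (in this order) form a gate.

\begin{cclaim}\label{cl:pair}
The following statements hold.
\begin{enumerate}[$(a)$]
\item If $w\in W$ has type $k$ and $(i,j,k)\in\G$, then there is a compatible pair whose special points have types $i$ and $j$, and sum $w$.
\item If $h\in H\setminus W$, then there is a compatible pair whose special points both have type $o$, and have sum $h$.
\item Every block is the first member of some compatible pair, and the second member of some compatible pair.
\end{enumerate}
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:pair}]
Since $\Gamma\subset\Lambda$ and $\Omega\cap(\Lambda+\Gamma)=\emptyset$, a sum $x+x'$ with $x\in B$ and $x'\in B'$ can lie in $W$ only if both points are special. Since $\Lambda+\Lambda=G$, there are two blocks whose special points have any prescribed types and any prescribed sum in $H$. This proves $(a)$ and $(b)$. For $(c)$, pair the given block with one whose special point has its $G$-coordinate in $\Gamma$.
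\end{proof}

Now choose compatible pairs $(B_y,B_y')$, for $y\in\ZZ_{p_4}$, independently and uniformly at random. Regard $\ZZ_q$ as a union of copies of $H$, one over each element of $\ZZ_5\times\ZZ_{p_4}$. Place $W$ over $(0,0)$, and for each $y$ place $B_y$ over $(1,y)$ and $B_y'$ over $(-1,-y)$. Let $C_i$ be the set of all points of type $i$ that have been placed.

Since the number of blocks does not depend on $p_4$, the following two statements hold with probability tending to $1$ as $p_4\to\infty$.
\begin{enumerate}[(i)]
\item Every compatible pair is equal to $(B_y,B_y')$ for some $y\ne0$.
\item For every non-zero $u\in\{0,2,-2\}\times\ZZ_{p_4}$ and all blocks $B$ and $B'$, we can write $u=u'+u''$ with $B$ placed over $u'$ and $B'$ placed over $u''$.
\end{enumerate}
Indeed, each $u$ in (ii) has $(p_4-1)/2$ decompositions with $u',u''\in\{\pm1\}\times\ZZ_{p_4}$ that involve disjoint pairs of distinct indices $y$. By Claim~\ref{cl:pair}$(c)$, these succeed independently with probability bounded away from zero, so (ii) follows by a union bound. Fix a choice satisfying (i) and (ii). The sets $C_i$ are disjoint, and they are non-empty because every block contains every type.

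To prove (C1), consider a solution of $x+x'=x''$ among the placed points. Up to interchanging $x$ and $x'$, the $\ZZ_5$-coordinates must be $(0,0,0)$, $(1,0,1)$, $(-1,0,-1)$ or $(1,-1,0)$. The first case is impossible, since $\Omega$ is sum-free. In the next two, $x$ and $x''$ lie over the same element, and Claim~\ref{cl:block}$(a)$ applies. In the last, $x\in B_y$ and $x'\in B_y'$ for some $y$, and this pair of blocks is compatible.

Property (C2) follows from Claim~\ref{cl:block}$(b)$ for the points of the blocks, and from Claim~\ref{cl:pair}$(a)$ and (i) for the points of $W$. Property (C3) follows from Claim~\ref{cl:block}$(c)$ over $\{\pm1\}\times\ZZ_{p_4}$, from Claim~\ref{cl:pair}$(b)$ and (i) over $(0,0)$, and from (ii) and the equality $\Lambda+\Lambda=G$ everywhere else.

Finally, given a gate $(i,j,k)$, let $x$ be a point of type $k$ in a basic block, with $\ZZ_2$-coordinate~$0$. The point $x'$ of type $i$ which was chosen for $x$ and this gate has $G$-coordinate $(1,10^r,10^r)$ for some $r$, and has non-zero $\ZZ_{p_3}$-coordinate. By Claim~\ref{cl:pair}$(c)$ and (i), this block is placed over $(1,y)$ for some $y\ne0$. All six coordinates of the resulting copy of $x'$ are non-zero, so it is a unit of $\ZZ_q$. This proves (C4).
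\end{proof}

\section{Proof of Theorems~\ref{thm:zero}, \ref{thm:none}, \ref{thm:below} and~\ref{thm:set}}\label{sec:proofs}

All four theorems will be deduced from a single proposition. For Theorems~\ref{thm:zero} and~\ref{thm:set} we apply it to the digit sets alone. For Theorem~\ref{thm:none} we add one dense set, defined by its leading digit. For Theorem~\ref{thm:below} we add two, in such a way that infinitely many individual coins each have a small effect on the density.

\begin{defn}
A \emph{system} consists of a finite set $I$ with a distinguished element $o$, a set of gates $\G\subset I^3$, and sets $Y_i^-\subset Y_i^+\subset\N$ for $i\in I$, such that the following hold.
\begin{enumerate}
\item[(S1)] $(Y_i^++Y_j^+)\cap Y_k^-=\emptyset$ for every $(i,j,k)\in\G$.
\item[(S2)] For each $k\in I$, the set $\N\setminus Y_k^+$ is, up to finitely many elements, a finite union of sets each of which is covered by $(Y_i^-,Y_j^-)$ for some gate $(i,j,k)$.
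\item[(S3)] $(Y_o^-,Y_o^-)$ covers $\N$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:system}
Given a system, let $q$ and $(C_i)_{i\in I}$ be as in Proposition~\ref{prop:cyclic}, and define
$$U^\pm\,=\,\bigcup_{i\in I}\big\{n\in Y_i^\pm \,:\, n\bmod q\in C_i\big\}.$$
Then $U^-$ and $U^+$ satisfy the hypotheses of Lemma~\ref{lem:trap}. In particular, $R\cap U^-\subset S\subset U^+$ with positive probability.
\end{prop}

\begin{proof}
By (C1) and (S1), the sets $U^++U^+$ and $U^-$ are disjoint. Let $n\notin U^+$ be large. If $n\bmod q\in C_k$, then $n\notin Y_k^+$, so $n$ lies in one of the finitely many sets given by (S2). Let $(i,j,k)$ be the corresponding gate. By (C2), there is an $a\in C_i$ with $n-a\in C_j$ modulo $q$. Since $q$ is coprime to $b$, there are at least $n^c$ representations $n=x+y$ with $x\in Y_i^-$, $y\in Y_j^-$ and $x\equiv a\pmod q$, where $c>0$ depends only on the system. In each of these, $x,y\in U^-$. If $n\bmod q$ lies in none of the sets $C_k$, we argue in the same way using (C3) and (S3).
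\end{proof}

The \emph{basic system} is defined as follows. The types are the digit sets $Y\in\D$, with $Y^-=Y^+=Y$, and $o=K(F_0)$. The gates are all triples $(A,B,Y)\in\D^3$ with $(A+B)\cap Y=\emptyset$. Then (S1) holds by definition, and (S3) is Lemma~\ref{lem:full}$(a)$. Since $\D$ is finite, (S2) follows from Proposition~\ref{prop:digits} and Lemma~\ref{lem:cube}.

\begin{proof}[Proof of Theorems~\ref{thm:zero} and~\ref{thm:set}]
Choose $b$ so large that $\log_bL<1/2+\eps$, and apply Proposition~\ref{prop:system} to the basic system. The set $U=U^-=U^+$ is sum-free, every large $n\notin U$ has at least $n^c$ representations as a sum of two of its elements, and $S\subset U$ with positive probability. By~\eqref{eq:sparse},
$$|U\cap[n]|\,\le\,|\D|\cdot L\cdot n^{\log_bL}\,\le\, n^{1/2+\eps}$$
for all sufficiently large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:none}]
Add to the basic system a type $*$ and the gate $\big(K(F_1),K(F_1),*\big)$. Let $Y_*^-$ be the set of integers with leading digit $2$, and let $Y_*^+$ be the set of integers whose leading digit is not $b-1$. By Lemma~\ref{lem:full}$(b)$, this is again a system, so $R\cap U^-\subset S\subset U^+$ with positive probability. On this event, the strong law of large numbers and~\eqref{eq:sparse} imply that almost surely
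$$\big|S\cap[2b^\ell,3b^\ell)\big|\,\ge\,\bigg(\frac{|C_*|}{2q}-o(1)\bigg)b^\ell\qquad\text{and}\qquad\big|S\cap[(b-1)b^\ell,b^{\ell+1})\big|\,=\,o(b^\ell)$$
as $\ell\to\infty$. If $S$ had a density, then both quantities would be $(d(S)+o(1))b^\ell$.
\end{proof}

For the last proof it is convenient to use the ring of $b$-adic integers. If $\eta$ is a non-zero element of this ring, we write $v(\eta)$ for the position of its lowest non-zero digit, and $\lambda(\eta)$ for that digit, regarded as a residue modulo $b$.

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Fix a digit $g\in[b/20,b/10]$ which is coprime to $10$ and at distance at least $2$ from $F_0$, and let
$$\omega\,=\,g+gb+gb^2+\cdots\,=\,-\frac{g}{b-1}.$$
None of $\omega$, $2\omega$ and $3\omega$ lies in $\ZZ$. Put $a_k=g(1+b+\cdots+b^{k-1})=\omega-b^k\omega$, and define
\begin{gather*}
A=\{a_k : k\in\N\},\qquad Z=\big\{n\in\N : \lambda(n-2\omega)=1\big\},\\
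Q=\big\{n\in\N : b^{v(n-2\omega)}>\sqrt n\big\}.
\end{gather*}
The set $A$ is a digit set, with $V=\varphi(g)=\{0,g\}$, $V_0=\{g\}$ and $\varphi(0)=\{0\}$. The elements of $Q$ in $(N/2,N]$ lie in a single residue class to a modulus greater than $\sqrt{N/2}$. Hence $|Q\cap[N]|=O(\sqrt N)$, and both $Q$ and $Q+A$ have density zero. For every $k$, the set $Z$ is a union of classes modulo $b^k$ together with part of one further class, so its intersection with any arithmetic progression has a density.

\begin{cclaim}\label{cl:Z}
$\N\setminus(Z\cup Q)$ is a finite union of sets, each of which is covered by a pair $(X,X')\in\D^2$ with $(X+X')\cap Z=\emptyset$.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:Z}]
Call $h\in[0,b-2]$ \emph{admissible} if it is at distance at least $2$ from $F_0\cup\{g\}$. For such an $h$, let $X_h$ be the set of integers whose sequence of digits consists of some (possibly no) copies of $g$, followed by $h$, and then by elements of $F_0$. Then $X_h\in\D$, and $\lambda(x-\omega)=h-g$ for every $x\in X_h$.

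Let $r\notin\{0,1\}$ be a residue modulo $b$. All but $O(\sqrt b)$ digits are admissible, so we may choose admissible $h,h'\ne g+1$ with $(h-g)+(h'-g)\equiv r$. If $x\in X_h$ and $x'\in X_{h'}$, then $\lambda(x+x'-2\omega)\in\{h-g,\,h'-g,\,r\}$, and so $x+x'\notin Z$.

Now suppose that $n\notin Q$ and $\lambda(n-2\omega)=r$, and let $k=v(n-2\omega)$. With $a_0=0$, we have
$$n\,=\,(a_k+hb^k)+(a_k+h'b^k)+b^{k+1}n'$$
for some integer $n'\ge\sqrt n/b-2$. Each representation $n'=y+y'$ with $y,y'\in K(F_0)$ gives an element $a_k+hb^k+b^{k+1}y$ of $X_h\cap(n-X_{h'})$. By Lemma~\ref{lem:full}$(a)$, it follows that $(X_h,X_{h'})$ covers the set of all such $n$.
\end{proof}

We add two types to the basic system. The first, which we call $Z$, has $Y_Z^-=Z$ and $Y_Z^+=Z\cup Q$, and comes with the gates $(X,X',Z)$ given by Claim~\ref{cl:Z}. The second, $*$, has $Y_*^-=\emptyset$ and $Y_*^+=\N$, and comes with the single gate $(A,Z,*)$. The result is a system. Let $q$ and $(C_i)$ be given by Proposition~\ref{prop:cyclic}, and note that $g$ is a unit modulo $q$. Multiplying all the sets $C_i$ by a unit preserves (C1)--(C4). By (C4), we may therefore assume that
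\begin{equation}\label{eq:unit}
g\in C_A\qquad\text{and}\qquad(g+C_Z)\cap C_*\ne\emptyset.
\end{equation}
Let $\E$ be the event that $R\cap U^-\subset S\subset U^+$, which has positive probability by Proposition~\ref{prop:system}.

\begin{cclaim}\label{cl:linear}
There exist a constant $\beta$ and a summable sequence of constants $w_k\ge0$, infinitely many of which are positive, such that almost surely on $\E$,
\begin{equation}\label{eq:linear}
d(S)\,=\,\beta-\sum_{k\ge1}w_k\,\xi_{a_k}.
\end{equation}
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:linear}]
On $\E$, the part of $S$ lying outside the classes in $C_Z\cup C_*$ has density zero, by~\eqref{eq:sparse}. In the classes in $C_Z$, the set $S$ agrees with $R\cap Z$ outside $Q$, so this part almost surely has a density, which is a constant. It remains to consider a class $r\in C_*$. Working modulo $q$, let
$$J_r\,=\,\big\{k\in\N \,:\, a_k\in C_A\text{ and }r-a_k\in C_Z\big\}.$$
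Since $a_{k+1}=ba_k+g$ and $b$ is a unit, the sequence $(a_k)$ is purely periodic modulo $q$. Thus each $J_r$ is either empty or infinite, and by~\eqref{eq:unit} at least one is infinite.

Let $S_r$ be the set of $n\in R$ with $n\equiv r\pmod q$ for which there is no $k\in J_r$ such that $a_k\in R$ and $n-a_k\in R\cap Z$. The only gate with third entry $*$ is $(A,Z,*)$. Hence, by (C1), on the event $\E$ the part of $S$ in the class $r$ agrees with $S_r$ outside the set $Q+A$, which has density zero. So it suffices to find the density of $S_r$, and we do this without conditioning on $\E$. We first fix the coins in the classes in $C_A$; those in the classes in $C_Z\cup C_*$ remain independent and fair.

Write $\eta=n-3\omega$, and split the class $r$ into arithmetic progressions $P_{v,\lambda}$ according to the values $v=v(\eta)$ and $\lambda=\lambda(\eta)$. Since $n-a_k-2\omega=\eta+b^k\omega$, we have
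$$\lambda(n-a_k-2\omega)\,=\,\begin{cases}g&\text{if }k<v,\\ \lambda&\text{if }k>v.\end{cases}$$
Recall that $g\ne1$. There are two cases, and in each we use the strong law of large numbers for bounded variables with a finite range of dependence.

\bigskip
\noindent\textbf{Case 1:} $\lambda=1$.
\medskip

If $J_r$ is empty, then $S_r$ has relative density $1/2$ in $P_{v,\lambda}$. Otherwise there are almost surely infinitely many $k\in J_r$ with $k>v$ and $a_k\in R$. For each such $k$, we have $n-a_k\in Z$ for all large $n\in P_{v,\lambda}$. Using any $t$ of these values of $k$, we see that $S_r$ has relative upper density at most $2^{-t}$ in $P_{v,\lambda}$. Its relative density is therefore zero.

\bigskip
\noindent\textbf{Case 2:} $\lambda\ne1$.
\medskip

Now $n-a_k\in Z$ is possible only for $k=v$. If $v\notin J_r$, then $S_r$ has relative density $1/2$ in $P_{v,\lambda}$. If $v\in J_r$, then almost surely
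$$d(S_r\cap P_{v,\lambda})\,=\,\frac12\,d(P_{v,\lambda})-\frac{\xi_{a_v}}4\,d\big(P_{v,\lambda}\cap(Z+a_v)\big).$$
The last density is positive when $\lambda=1-g$, since then $n-a_v\in Z$ for all large $n\in P_{v,\lambda}$.

\medskip
The progressions with $v\ge t$ all lie in one residue class modulo $b^t$, so we may sum these densities over all $v$ and $\lambda$. Summing also over $r\in C_*$ gives~\eqref{eq:linear}, with $w_k>0$ whenever $k$ belongs to some $J_r$.
\end{proof}

For any $t\in\N$, we can choose $t$ positive weights $w_k$, each less than half of the previous one. Their $2^t$ subset sums are distinct. Conditioning on all the other coins, we see that the right-hand side of~\eqref{eq:linear} takes any given value with probability at most $2^{-t}$. So its distribution has no atoms, and this remains true after conditioning on $\E$. By Theorem~\ref{thm:above}, the values of $d(S)$ outside $(0,1/6)$ almost surely lie in a fixed countable set. Hence $0<d(S)<1/6$ almost surely on $\E$, and the theorem follows.
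\end{proof}

\end{document}
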